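\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H_\theta}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\vep}{\varepsilon}
\newcommand{\vv}{\mathsf v}
\newcommand{\TT}{\mathsf T}
\newcommand{\Vt}{V_\theta}
\newcommand{\NA}{\mathrm{NA}}
\newcommand{\FS}{\mathrm{FS}}
\DeclareMathOperator{\MA}{MA}
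\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title[The Yau--Tian--Donaldson problem in big classes]{The Yau--Tian--Donaldson problem in big cohomology classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the uniform Yau--Tian--Donaldson correspondence fails outside the K\"ahler cone: there is a uniformly K-stable big line bundle whose Mabuchi functional is unbounded below. For big $\R$-divisors no algebraic stability condition can repair this, because the existence of a minimizer is not invariant under field automorphisms of $\C$. We also determine what remains true. In every big class on a compact K\"ahler manifold, uniform K-stability is equivalent to coercivity up to an error sublinear in the oscillation. Under an analytic log terminality condition, it is equivalent to coercivity and to the existence of a nonempty compact set of minimizers.
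\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$. The constant scalar curvature K\"ahler (cscK) metrics in a K\"ahler class are the minimizers of the Mabuchi functional $\cM$. This functional is convex along weak geodesics \cite{BB17}. In the absence of holomorphic vector fields it has a minimizer exactly when it is coercive \cite{DR17,BDL20,CC21}.

The Yau--Tian--Donaldson problem asks for an algebraic criterion. Criteria using strengthened forms of K-stability were found in \cite{Li22,BJ25,DZ25,MW25}. Trusiani then proved that coercivity is equivalent to uniform K-stability, for ample classes \cite{Tru26a} and for K\"ahler classes \cite{Tru26b}. Ample classes on klt varieties are treated in \cite{FHX26}.

\smallskip

Big classes are the bimeromorphically invariant setting for this problem. Di Nezza, Trapani and Trusiani \cite{DTT} defined the Mabuchi functional of a big class $\alpha=\{\theta\}$. They proved that it is convex up to an error governed by Fujita approximations, and this error is removed by \cite{Tru26b}. Dervan and Reboulet \cite{DeR26} introduced uniform K-stability for big line bundles. They expect it to be equivalent to the existence of suitably defined cscK metrics. For twisted K\"ahler--Einstein metrics in big classes, an existence theorem of this kind is due to Darvas and Zhang \cite{DZ24}.

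Let $\cH$ be the set of $\theta$-psh functions with minimal singularities, $\Vt$ its largest nonpositive element, and $J$ the Aubin functional. We call $\cM$ \emph{coercive} if $\cM\ge\sigma J-C$ on $\cH$ for some $\sigma>0$. As in \cite{BDL20}, a \emph{weak cscK metric} is a minimizer of $\cM$; here we minimize over potentials of finite entropy. The class $\alpha$ is \emph{uniformly K-stable} if $\cM^{\NA}\ge\sigma J^{\NA}$ on all test configurations for some $\sigma>0$, the invariants being positive intersection numbers (Definition \ref{def:tc}).

Our first result is that the expected correspondence is false.

\begin{theorem}\label{thm:A}
There is a smooth projective variety with a uniformly K-stable big line bundle $\mathcal L$ whose Mabuchi functional is unbounded below. In particular $c_1(\mathcal L)$ contains no weak cscK metric.
\end{theorem}

The positive part of $\mathcal L$ is nef, and it is a limit of K\"ahler classes whose Mabuchi functionals are coercive with one and the same $\sigma$. So the stability of $\mathcal L$ has little to do with the conventions chosen for test configurations. One could still hope for a stronger algebraic condition. Once real coefficients are allowed, there is none.

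\begin{theorem}\label{thm:B}
There are smooth projective varieties $X,X'$ with ample canonical bundles, and nef and big classes $\alpha,\alpha'$ of $\R$-divisors on them, such that:
\begin{itemize}
\item[(i)] a field automorphism of $\C$ carries $(X',\alpha')$ to $(X,\alpha)$;
\item[(ii)] the Mabuchi functional of $\alpha'$ is coercive, and $\alpha'$ contains a weak cscK metric;
\item[(iii)] the Mabuchi functional of $\alpha$ is unbounded below.
\end{itemize}
Both classes are uniformly K-stable.
\end{theorem}

In (i) the automorphism acts on varieties and prime divisors and leaves the real coefficients unchanged.

\smallskip

We next identify the analytic content of K-stability, with no assumption on the class.

\begin{theorem}\label{thm:C}
Let $\alpha=\{\theta\}$ be a big class on a compact K\"ahler manifold, and let $\sigma\in\R$. Then $\cM^{\NA}\ge\sigma J^{\NA}$ on all test configurations if and only if for every $\vep>0$ there is $C_\vep$ such that
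\[
\cM(u)\ge\sigma J(u)-\vep\osc(u-\Vt)-C_\vep\qquad\text{for all }u\in\cH .
\]
In particular, a big class containing a weak cscK metric is K-semistable.
\end{theorem}

Test configurations therefore miss only those degenerations in which a vanishing amount of mass goes very deep. We say that $\alpha$ is \emph{analytically log terminal} if, for some $\delta,C>0$,
\begin{equation}\label{LT}\tag{LT}
\cM\ge\delta\Ent-C(1+J)\qquad\text{on }\cH .
\end{equation}
Since $C$ is arbitrary, this is not a global stability condition. It holds for every K\"ahler class, and for the pull-back of every K\"ahler class on a variety with klt singularities (Remark \ref{rk:klt}). It also holds for the class $\alpha'$ above, which is not of this form.

\begin{theorem}\label{thm:D}
Let $\alpha$ be an analytically log terminal big class on a compact K\"ahler manifold. The following are equivalent:
\begin{itemize}
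\item[(i)] $\alpha$ is uniformly K-stable;
\item[(ii)] $\cM$ is coercive;
\item[(iii)] the normalized potentials of weak cscK metrics form a nonempty $d_1$-compact set.
\end{itemize}
The supremum of the admissible constants $\sigma$ is the same in {\rm(i)} and {\rm(ii)}.
\end{theorem}

By Theorem \ref{thm:B}, condition \eqref{LT} is not invariant under automorphisms of $\C$, so it has no algebraic equivalent.

\smallskip

The main difficulty in Theorems \ref{thm:C} and \ref{thm:D} is that the Ricci energy of a big class need not be continuous, even where the entropy is bounded. We show that it cannot concentrate along a geodesic ray (Lemma \ref{lem:tight}). We also show that, under \eqref{LT}, concentration cannot lower $\cM$ (Proposition \ref{prop:lsc}). To pass from rays to test configurations we use the multiplier ideals of \cite{BBJ21} and the log discrepancy twist of \cite{DZ25}.

The counterexamples start from Lesieutre's observation \cite{Les14} that a real class can be nef on the very general member of a family of surfaces and fail to be nef along countably many hypersurfaces. From such a family we build varieties that are stable for very general parameters and violently unstable for a dense set of parameters. A Liouville-type parameter has the algebraic properties of the former and the analytic behaviour of the latter. Cutkosky's construction \cite{Cut86} then realizes the irrational class as the positive part of a line bundle.

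We do not prove smoothness or uniqueness of weak cscK metrics, and we do not treat coercivity modulo automorphisms. The examples have dimensions $205$ and $202$, which we have not tried to lower.

\section{Preliminaries}

We normalize $\int_X\omega^n=1$ and $dd^c\log|z|^2=\delta_0$. Let $\theta$ be a smooth form in a big class $\alpha$ of volume $\vv$. Products of currents are non-pluripolar products \cite{BEGZ10}; they are local in the plurifine topology. We write $\theta_u=\theta+dd^cu$ and $\MA(u)=\vv^{-1}\theta_u^n$. We denote by $P_\theta(f)$ the largest $\theta$-psh function below $f$, and put $P_\theta(u,v)=P_\theta(\min(u,v))$. The classes of full mass and of finite energy are $\cE\supset\cE^1$. We set
\[
u^c=\max(u,\Vt-c),\qquad q=1+\tfrac1n,
\]
and fix $\rho_0\le0$ with $\theta_{\rho_0}\ge c_0\omega$, $c_0>0$. We use the following facts.

\begin{itemize}
\item[(P1)] The total mass of a mixed product increases when the potentials become less singular. It does not change when $\Vt$ is replaced by an element of $\cE$ \cite{DDL2}.
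\item[(P2)] If potentials converge in capacity and the total masses of their mixed products converge, then these products converge weakly. This persists after multiplication by uniformly bounded quasi-continuous functions converging in capacity \cite[Theorem 2.2]{DTT}.
\item[(P3)] If $u,w\in\cH$ and $T$ is a product of $n-k$ closed positive $(1,1)$-currents, then $\int_{\{u<w\}}\theta_w^k\wedge T\le\int_{\{u<w\}}\theta_u^k\wedge T$ \cite{BEGZ10,DDL2}.
\item[(P4)] If $f$ is smooth, then $\theta^n_{P_\theta(f)}=\mathbf 1_{\{P_\theta(f)=f\}}\theta_f^n$ \cite{DNT21}. If $u,v\in\cE$, then $w=P_\theta(u,v)$ lies in $\cE$ and $\theta_w^n\le\mathbf 1_{\{w=u\}}\theta_u^n+\mathbf 1_{\{w=v\}}\theta_v^n$. Moreover $P_\theta(u+c,v)\nearrow v$ almost everywhere as $c\to\infty$ \cite{DDL1,DDL2}.
\item[(P5)] The space $(\cE^1,d_1)$ is complete, and $d_1(u,v)=E(v)-E(u)$ if $u\le v$. Convergence in $d_1$ implies convergence in $L^1$ and in capacity. The envelope $P_\theta(u,v)$ and the psh geodesic from $u$ to $v$ depend continuously on $u,v$. Psh geodesics are $d_1$-geodesics along which $E$ is affine. One has $|\sup u|\le C(1+d_1(u,\Vt))$ \cite{DDL3}.
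\end{itemize}

\subsection{Energies}
Let $u\in\cH$, and let $\chi$ be a smooth closed real $(1,1)$-form or a closed positive $(1,1)$-current. Set
\[
E(u)=\frac1{(n+1)\vv}\sum_{j=0}^n\int_X(u-\Vt)\theta_u^j\wedge\theta_{\Vt}^{n-j},\qquad
E_\chi(u)=\frac1\vv\sum_{j=0}^{n-1}\int_X(u-\Vt)\theta_u^j\wedge\theta_{\Vt}^{n-1-j}\wedge\chi,
\]
\[
\bar\chi=\frac n\vv\int_X\theta_{\Vt}^{n-1}\wedge\chi,\qquad J_\chi=E_\chi-\bar\chi E,\qquad J(u)=\sup u-E(u).
\]
Let $\chi$ and $f$ be smooth, $u,v\in\cH$, and $\nu_u=\frac n\vv\theta_u^{n-1}\wedge\omega$. Integration by parts \cite[Theorem 1.14]{BEGZ10} gives
\begin{gather}
E_\chi(v)-E_\chi(u)=\frac1\vv\sum_{j=0}^{n-1}\int_X(v-u)\theta_u^j\wedge\theta_v^{n-1-j}\wedge\chi,\label{eq:cocycle}\\
E_{dd^cf}(u)=\int_Xf\,(\MA(u)-\MA(\Vt)),\label{eq:exact}\\
\int_X(v-u)\MA(v)\le E(v)-E(u)\le\int_X(v-u)\MA(u).\label{eq:concave}
\end{gather}
The last line holds on $\cE^1$. If $u\le v$, we also have
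\begin{equation}\label{eq:nu}
\frac1n\int_X(v-u)\nu_u\le E_\omega(v)-E_\omega(u)\le\int_X(v-u)\nu_u,
\end{equation}
\begin{equation}\label{eq:chi}
|E_\chi(v)-E_\chi(u)|\le C_\chi\,(E_\omega(v)-E_\omega(u)).
\end{equation}
By \eqref{eq:exact}, $J_\chi$ depends only on the class of $\chi$, up to a bounded term.

For $u\in\cE^1$ let $E_\omega(u)\ge-\infty$ be the decreasing limit of $E_\omega(u^c)$. By (P2), $E_\omega$ is upper semicontinuous for $d_1$. If $E_\omega(u)$ is finite, then $E_\chi(u)=\lim_cE_\chi(u^c)$ exists for all smooth $\chi$, and we define the \emph{tail}
\[
\TT_c(u)=E_\omega(u^c)-E_\omega(u)\ge0 .
\]
By truncation, \eqref{eq:chi} extends to such potentials, and so does \eqref{eq:cocycle} when $v-u$ is bounded.

\begin{lemma}\label{lem:tail}
Let $u,w\in\cE^1$ satisfy $u,w\le\Vt$, $E_\omega(w)>-\infty$ and $u\ge w-a$ with $a\ge0$. Then $\TT_{2a+2c}(u)\le2^nn\,\TT_c(w)$ for $c\ge0$. Consequently, if $u_j\to u$ in $d_1$ and $u_j\ge w-a$, then $E_\chi(u_j)\to E_\chi(u)$ for all smooth $\chi$.
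\end{lemma}

\begin{proof}
By truncation we may assume $u,w\in\cH$. For $r\ge0$,
\[
\{u<\Vt-2a-2r\}\subset\{w<\tfrac12(u+\Vt)-r\}\subset\{w<\Vt-r\}.
\]
Since $\nu_u\le2^{n-1}\nu_{(u+\Vt)/2}$, (P3) gives $\nu_u\{u<\Vt-2a-2r\}\le2^{n-1}\nu_w\{w<\Vt-r\}$. Integrate over $r\ge c$ and use \eqref{eq:nu}. In the last assertion the tails are therefore uniformly small, while $E_\chi(u_j^c)\to E_\chi(u^c)$ by (P2).
\end{proof}

The next estimate replaces the H\"older continuity of $E_\omega$ that holds in K\"ahler classes.

\begin{lemma}\label{lem:key}
For every $\vep>0$ there is $C_\vep$ with the following property. Let $u\le v\le\Vt$ be in $\cE^1$ with $E_\omega(u)>-\infty$. Let $T\ge1$ satisfy $\int_X(\Vt-u)^q\MA(u)\le T^q$. Then
\[
E_\omega(v)-E_\omega(u)\le C_\vep(E(v)-E(u))+\vep T+2n\,\TT_T(u).
\]
\end{lemma}

\begin{proof}
Truncation does not increase the $q$-th moment, so we may assume $u,v\in\cH$ and $\vep<1$. We estimate $\int(v-u)\nu_u$. Put $B=\{u>\Vt-2T\}$. Outside $B$ we have $v-u\le2(u^T-u)$, so $X\setminus B$ contributes at most $2n\TT_T(u)$. On $B$ we have $v-u\le2T$.

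For $R>3$ put $\Omega=\{\rho_0\le\Vt-RT\}$ and
\[
w'=\max\big(u,\ (1-3/R)\Vt+(3/R)\rho_0+T\big)\in\cH .
\]
The first entry is the larger one on $B\cap\Omega$, and the second is the larger one on $\{\rho_0>\Vt-R/3\}$. As $\nu_{w'}$ has mass $\bar\omega$, locality gives
\[
\nu_u(B\cap\Omega)\le\bar\omega-(1-3/R)^{n-1}\nu_{\Vt}\{\rho_0>\Vt-R/3\}.
\]
Fix $R=R(\vep)$ so that the right side is at most $\vep$.

For $0<\eta\le\vep/(2R)$ put $w=(1-\eta)v+\eta\max(\rho_0,\Vt-RT)$. Then $v-\vep T/2\le w\le v+\eta(\Vt-u)$. For $r\ge\vep T$ this gives
\[
\{v-u>r\}\subset\{u<w-r/2\}\subset\{v-u>r/4\}\cup\{\Vt-u>\vep T/(4\eta)\}.
\]
Outside $\Omega$ we have $\theta_w\wedge\theta_u^{n-1}\ge c_0\eta\,\omega\wedge\theta_u^{n-1}$. By (P3) and the moment bound,
\[
\nu_u(\{v-u>r\}\setminus\Omega)\le\frac n{c_0\eta}\Big(\MA(u)\{v-u>r/4\}+(4\eta/\vep)^q\Big).
\]
Since $q>1$, we can fix $\eta$ so that the last term contributes at most $\vep$. Integrating over $0\le r\le2T$ yields
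\[
\int_B(v-u)\nu_u\le(\bar\omega+4)\vep T+\frac{4n}{c_0\eta}\int_X(v-u)\MA(u).
\]
The last integral is at most $(n+1)(E(v)-E(u))$. Renaming $\vep$ finishes the proof.
\end{proof}

\subsection{Plurisubharmonic geodesics}
We put $s=-\log|z|^2$. A \emph{subgeodesic} is a curve $(u_s)$ for which $U(x,z)=u_s(x)$ is $\theta$-psh. The \emph{psh geodesic} is the largest subgeodesic with given endpoints. If these lie in $\cH$, it is uniformly Lipschitz in $s$ \cite{DDL1}.

If $U$ is $\theta$-psh and $U-\Vt$ is locally bounded, then
\begin{equation}\label{eq:ddc}
\begin{gathered}
dd^c_zE(u_z)=\frac1{(n+1)\vv}\int_X\theta_U^{n+1},\qquad dd^c_zE_\chi(u_z)=\frac1\vv\int_X\theta_U^n\wedge\chi,\\
dd^c_z\int_X(u_z-\Vt)\MA(\Vt)=\frac1\vv\int_X\theta_U\wedge\theta_{\Vt}^n ,
\end{gathered}
\end{equation}
with fibre integrals on the right. The first formula is in \cite[Section 6]{BBGZ13}, and all three have the same proof. One writes $\theta_U^k-\theta_{\Vt}^k=dd^c(U-\Vt)\wedge\sum_j\theta_U^j\wedge\theta_{\Vt}^{k-1-j}$ and integrates by parts against a test function of $z$. By truncation, $E_\omega$ is convex along every subgeodesic in $\cE^1$.

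If $(w_s)_{0\le s\le T}$ is a psh geodesic starting at $\Vt$, then $\sup w_s$ is linear in $s$. Indeed, let $m=\sup w_T$. Convexity gives $\sup w_s\le sm/T$, and the subgeodesic $w_T-(T-s)m/T$ gives the reverse inequality.

\section{Entropy}

If $u\in\cE$ and $\MA(u)=f\omega^n$, we set $\Ent(u)=\int_Xf\log f\,\omega^n$; otherwise $\Ent(u)=+\infty$. We write $\Ent(X,\theta)$ for the set of $u\in\cE$ of finite entropy. Entropy is lower semicontinuous for weak convergence of measures, and
\begin{equation}\label{eq:gibbs}
\int_Xg\,\MA(u)\le\Ent(u)+\log\int_Xe^g\omega^n .
\end{equation}
With Skoda's integrability theorem and \eqref{eq:concave}, this gives $\Ent(X,\theta)\subset\cE^1$ and $J\le C(1+\Ent)$.

The Moser--Trudinger inequality of \cite{DGL21} states that, for $u\in\cE^1$ with $\sup u=0$,
\begin{equation}\label{eq:MT}
\int_X\exp\big(c\,(1+J(u))^{-1/n}(\Vt-u)^q\big)\,\omega^n\le C ,
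\end{equation}
where $c,C>0$ do not depend on $u$. Hence
\begin{equation}\label{eq:moment}
\int_X(\Vt-u)^q\MA(u)\le C(1+\Ent(u))^q .
\end{equation}

It also follows that \emph{the sets $\{\sup u=0,\ \Ent(u)\le C\}$ are $d_1$-compact}. Indeed, suppose that a sequence $u_j$ in such a set converges to $u$ in $L^1$. Then $u\in\cE^1$, and $\int e^{k|u_j-u|}\omega^n\to1$ for every $k$ by \eqref{eq:MT}. So $\int|u_j-u|\MA(u_j)\to0$ by \eqref{eq:gibbs}. Upper semicontinuity of $E$ and \eqref{eq:concave} give $E(u_j)\to E(u)$. Comparing both functions with $(\sup_{i\ge j}u_i)^*$ shows that $d_1(u_j,u)\to0$.

\begin{lemma}\label{lem:current}
Let $u\in\cH$ have finite entropy and $\sup u=0$.
\begin{itemize}
\item[(i)] If $\rho\le0$ is $\theta$-psh, then $-E_{\theta_\rho}(u)\le(n+1)J(u)-\int_X\rho\,\MA(u)$.
\item[(ii)] If $\chi$ is smooth and $T=\chi+dd^c\psi\ge0$, then
\[
E_\chi(u)+\int_X\psi\,(\MA(u)-\MA(\Vt))\le E_T(u)\le0 .
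\]
The first inequality is an equality when $\bar T=\bar\chi$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Comparing the defining sums gives $E_{\theta_{\Vt}}(u)\ge-(n+1)J(u)$. Integrating by parts,
\[
E_{\theta_{\rho^c}}(u)=E_{\theta_{\Vt}}(u)+\int_X(\rho^c-\Vt)(\MA(u)-\MA(\Vt))\ge-(n+1)J(u)+\int_X\rho\,\MA(u).
\]
Let $c\to\infty$, using locality and $u\le\Vt$.

(ii) Choose $A>0$ with $A\omega\ge\chi$, and put $\psi_k=\max(\psi,-k)$. Formula \eqref{eq:exact} holds for $f=\psi_k$. Let $\Xi=\theta_u^j\wedge\theta_{\Vt}^{n-1-j}$. The positive measures $\Xi\wedge(A\omega+dd^c\psi_k)$ and $\Xi\wedge(A\omega-\chi+T)$ agree on $\{\psi>-k\}$. Integrating $u-\Vt\le0$ and letting $k\to\infty$ gives the inequality. If $\bar T=\bar\chi$, the two measures have the same mass by (P1). The first then converges to the second in total variation.
\end{proof}

The next approximation is the zero temperature limit of \cite{Ber19,DZ25}.

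\begin{lemma}\label{lem:approx}
Let $u\in\Ent(X,\theta)$ with $\sup u=0$. Then $-E_\omega(u)\le C(1+\Ent(u))$. There are $u_k\in\cH$ with $u_k\to u$ in $d_1$, $\Ent(u_k)\to\Ent(u)$ and $E_\chi(u_k)\to E_\chi(u)$ for all smooth $\chi$.
\end{lemma}

\begin{proof}
For $u\in\cH$ the bound follows from Lemma \ref{lem:current}(i) with $\rho=\rho_0$, and \eqref{eq:gibbs}.

In general, put $\tilde u=\max(u,-j)$, with $j$ so large that $k\int(\tilde u-u)\MA(u)\le1/k$. By \cite{BEGZ10,DDL2} there is $u_k\in\cH$ with $\MA(u_k)=e^{k(u_k-\tilde u)}\omega^n$. By \eqref{eq:concave} and \eqref{eq:gibbs},
\[
\Ent(u_k)\le k\int_X(u_k-u)\MA(u_k)\le k(E(u_k)-E(u))\le k\int_X(u_k-u)\MA(u)\le\Ent(u)+\tfrac1k .
\]
Choose $a>0$ with $e^{-au}\in L^2$, and $\varphi\in\cH$ with $\MA(\varphi)=e^{a(\varphi-u)}\omega^n$. The function
\[
(1-\tfrac ak)u+\tfrac ak\varphi-\tfrac nk\log\tfrac ka
\]
is a subsolution of the equation for $u_k$. The comparison principle \cite[Lemma 2.5]{DDL1} gives $u_k\ge u-o(1)$. Hence $u_k\to u$ in $d_1$, and $\Ent(u_k)\to\Ent(u)$. Upper semicontinuity gives the bound on $E_\omega(u)$, and Lemma \ref{lem:tail} gives the convergence of $E_\chi$.
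\end{proof}

We may thus define the Mabuchi functional on $\cH\cup\Ent(X,\theta)$ by
\[
\cM=\Ent-J_{\Ric(\omega)} .
\]
On $\cH$ it is the functional of \cite{DTT}, up to an additive constant. By (P4), $\cM(\Vt)$ is finite.

The following combination of \cite{DTT} and \cite{Tru26b} is announced in \cite{Tru26b}. We include the deduction because \cite{DTT} uses monotone approximations.

\begin{prop}\label{prop:convex}
$\cM$ is convex along psh geodesics in $\cH$.
\end{prop}

\begin{proof}
By \cite[Theorem B and Section 3]{Tru26b} there are modifications $Y_k\to X$ on which $\alpha=\beta_k+\{F_k\}$, with $\beta_k$ K\"ahler, $F_k$ effective, $\beta_k^n\to\vv$ and $\beta_k^{n-1}\cdot K_{Y_k/X}\to0$. Let $\phi_k$ be the corresponding model potentials and $\cM_k$ the relative Mabuchi functionals, with energies based at $\phi_k$. Given a geodesic $(u_t)_{0\le t\le1}$ with endpoints of finite entropy, let $u_{t,k}$ be the geodesic joining the envelopes $P_\theta[\phi_k](u_i)$. By \cite[Theorem 4.6]{DTT},
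\[
\cM_k(u_{t,k})\le(1-t)\cM_k(u_{0,k})+t\cM_k(u_{1,k})+\frac{n\|u_0-u_1\|_\infty}{2\beta_k^n}\,\beta_k^{n-1}\cdot K_{Y_k/X}.
\]
By \cite[Lemma 4.3]{DDL5} there are $\vep_k\to0$ and $\theta$-psh functions $\gamma_k$, with $\sup\gamma_k=0$, such that $\phi_k$ is less singular than $(1-\vep_k)\Vt+\vep_k\gamma_k$. Hence
\[
(1-\vep_k)u_t+\vep_k(\gamma_k-C)\le u_{t,k}\le u_t .
\]
So $u_{t,k}\to u_t$ in capacity, and likewise $\phi_k\to\Vt$. As $u_{t,k}-\phi_k$ is uniformly bounded, the energies converge by (P2). The entropy is lower semicontinuous. At the endpoints it converges by dominated convergence, because $\theta_{u_{i,k}}^n\le\theta_{u_i}^n$ \cite[Theorem 3.8]{DDL2} and the masses converge.
\end{proof}

\section{K-stability in big classes}

\subsection{Test configurations}
We transcribe to big classes the notion of stability for models \cite{Li22,MW25}; see \cite{DeR26} for big line bundles.

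\begin{definition}\label{def:tc}
A \emph{test configuration} consists of:
\begin{itemize}
\item a $\C^*$-equivariant projective modification $\cX\to X\times\PP^1$, which is an isomorphism over $\PP^1\setminus0$, with $\cX$ smooth and $\cX_0=\sum b_iE_i$ a simple normal crossing divisor;
\item an $\R$-divisor $D=\sum d_iE_i$ with all $d_i>0$.
\end{itemize}
Omitting pull-backs, let $\cA$ be the big class $\alpha+\{D\}$, and let $K^{\log}=K_{\cX/X\times\PP^1}+\cX_{0,\rm red}-\cX_0\ge0$. Set
\[
E^{\NA}=\frac{\langle\cA^{n+1}\rangle}{(n+1)\vv},\quad E^{\NA}_\chi=\frac{\langle\cA^n\rangle\cdot\{\chi\}}\vv,\quad \Ent^{\NA}=\frac{\langle\cA^n\rangle\cdot K^{\log}}\vv,\quad J^{\NA}=\frac{\langle\cA\cdot\alpha^n\rangle}\vv-E^{\NA},
\]
where brackets denote products of currents with minimal singularities. Finally set
\[
\cM^{\NA}=\Ent^{\NA}-E^{\NA}_{\Ric(\omega)}+\overline{\Ric(\omega)}\,E^{\NA}.
\]
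The class $\alpha$ is \emph{K-semistable} if always $\cM^{\NA}\ge0$. It is \emph{uniformly K-stable} if always $\cM^{\NA}\ge\sigma J^{\NA}$ for a fixed $\sigma>0$.
\end{definition}

Let $\sigma_i$ be the section defining $E_i$, measured with a smooth $S^1$-invariant metric. A \emph{Green function} of $\sum d_iE_i$ is a smooth $S^1$-invariant function $g$ on $\cX\setminus\cX_0$ such that $g+\sum d_i\log|\sigma_i|^2$ is smooth on $\cX$. We write $g_s$ for its restriction to a fibre with $-\log|z|^2=s$.

Fix a Green function $a\ge0$ of $K^{\log}$ and an invariant K\"ahler form $\Omega$ on $\cX$. Near $\cX_0$, the definition of $K^{\log}$ gives
\[
e^a\omega^n\wedge\frac{i\,dz\wedge d\bar z}{|z|^2}\asymp\frac{\Omega^{n+1}}{\prod|\sigma_i|^2}\ge c\,\Omega^n\wedge\frac{i\,dz\wedge d\bar z}{|z|^2}.
\]
Hence, for $s\ge1$ and every $\vep>0$,
\begin{equation}\label{eq:a}
\Omega_s^n\le Ce^{a_s}\omega^n,\qquad\int_1^\infty e^{-\vep s}\int_Xe^{a_s}\omega^n\,ds<\infty .
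\end{equation}

\begin{prop}\label{prop:slope}
Let $g$ be a Green function of $D$, and $v_s=P_\theta(g_s)$. For $s\ge1$ we have $|v_s-\Vt|\le Cs$ and $\Ent(v_s)\le\int_Xa_s\MA(v_s)+C$. Moreover, as $s\to\infty$,
\[
\frac1s\Big(E(v_s),\ E_\chi(v_s),\ J(v_s),\ \int_Xa_s\MA(v_s)\Big)\longrightarrow\big(E^{\NA},E^{\NA}_\chi,J^{\NA},\Ent^{\NA}\big).
\]
\end{prop}

\begin{proof}
The form $\theta+dd^cg$ extends to a smooth form $\Theta\in\cA$. The first two claims follow from $|g_s|\le Cs$, (P4) and \eqref{eq:a}.

The function $U=V_\Theta+g$ is $\theta$-psh on $X\times(\PP^1\setminus0)$, and $\Vt-C\le u_s\le v_s$. The slope at $s=+\infty$ of a radial subharmonic function on $\PP^1\setminus0$ is the total mass of its Laplacian. So by \eqref{eq:ddc}, $E$, $E_\chi$ and $J$ have the required slopes along $u_s$. For $J$ we use that $\int(u-\Vt)\MA(\Vt)=\sup u+O(1)$.

\smallskip
\textbf{Step 1: $E$ and $\sup$ have the same slopes along $v_s$ and $u_s$.}
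Let $s_j\to\infty$ be such that $E(v_{s_j})/s_j\to e$ and $\sup v_{s_j}/s_j\to m$. Let $W^j$ be the geodesic on $[0,s_j]$ from $\Vt$ to $v_{s_j}$. These geodesics are uniformly Lipschitz. A subsequence therefore converges in $L^1$ on every slice to a subgeodesic $W$, with $E(w_s)\ge es$ and $\sup w_s=ms$.

Take a small polydisc around a general point of $E_i$, on which $z=\zeta^{b_i}$ for a coordinate $\zeta$. Add a local potential of $\theta$ to $W^j$. The supremum of the result over $\{|z|^2=e^{-s}\}$ is convex in $s$. It is bounded at a fixed $s_0$, and it is at most $d_is_j/b_i+C$ at $s_j$. Thus $W\le g+C$ on the polydisc.

For large $A$, the function $W-g+A\log|z|^2$ is quasi-psh near $\cX_0$. By the above, its generic Lelong number along $E_i$ is at least $Ab_i$. Siu's decomposition shows that $W-g$ is bounded above near $\cX_0$. For large $C$, the function $\max(W-C,\Vt)$ extends by $\Vt$ to $\{s\le0\}$. Since $V_\Theta$ has minimal singularities, $W\le U+C'$. So $e$ and $m$ are at most the corresponding slopes along $u_s$. The reverse inequalities follow from $u_s\le v_s$.

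\smallskip
\textbf{Step 2: the other two limits.}
Apply Lemma \ref{lem:key} to $u_s-Cs\le v_s-Cs$ with $T=2Cs$. The tail vanishes, so $E_\chi(v_s)-E_\chi(u_s)=o(s)$.

For $t\in\R$, (P4) and \eqref{eq:concave} give
\[
E(P_\theta(g_s+ta_s))-E(v_s)\le t\int_Xa_s\MA(v_s).
\]
For small $|t|$, Step 1 shows that the left side has slope $\big(\Vol(\cA+tK^{\log})-\Vol(\cA)\big)/((n+1)\vv)$. The volume is differentiable on the big cone, with differential $(n+1)\langle\cA^n\rangle$ \cite{WN19,Tos26}. Letting $t\to0$ from both sides gives the last limit.
\end{proof}

\subsection{From geodesic rays to test configurations}
In this subsection $(w_s)_{s\ge0}$ is a psh geodesic ray in $\cE^1$ with
\begin{equation}\label{eq:ray}
w_0=\Vt,\qquad\sup w_s=0,\qquad\Ent(w_s)\le C(1+s).
\end{equation}

\begin{lemma}\label{lem:tight}
$\sup_{s\ge1}s^{-1}\TT_{2Ks}(w_s)\to0$ as $K\to\infty$.
\end{lemma}

\begin{proof}
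Put $y_s=\inf_{0<r<s}(w_r+Kr)$. By Kiselman's minimum principle \cite{Kis78}, applied on the convex set $\{0<r<s\}$, this is a subgeodesic. We have $y_s\le\min(\Vt,w_s+Ks)$. We also have $y_s\ge P_\theta(\Vt,w_s+Ks)$, because $r\mapsto w_r+Kr$ is a geodesic.

The function $E_\omega(y_s)$ is convex and nonpositive on $(0,\infty)$. Hence $E_\omega(y_s)\ge sE_\omega(y_1)$ for $s\ge1$. Since $w_s\ge y_s-Ks$, Lemma \ref{lem:tail} gives
\[
\TT_{2Ks}(w_s)\le-2^nn\,E_\omega(y_s)\le-2^nn\,s\,E_\omega\big(P_\theta(\Vt,w_1+K)\big).
\]
The last envelope lies above $w_1$ and increases to $\Vt$ as $K\to\infty$. Its energy $E_\omega$ tends to $0$ by Lemma \ref{lem:tail}.
\end{proof}

\begin{prop}\label{prop:ray}
If $\cM^{\NA}\ge\sigma J^{\NA}$ on all test configurations, then
\[
\limsup_{s\to\infty}\ \tfrac1s\big(\cM(w_s)-\sigma J(w_s)\big)\ge0 .
\]
\end{prop}

\begin{proof}
Fix an integer $k\ge2$. By \eqref{eq:gibbs}, $\MA(w_s)\{w_s\le-Ks\}\le C/K$ for $s\ge1$. By \eqref{eq:moment} and H\"older's inequality, we can choose an integer $K$ with
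\begin{equation}\label{eq:deep}
\int_{\{w_s\le-Ks\}}(\Vt-w_s)\MA(w_s)\le s/k^2\qquad(s\ge1).
\end{equation}
The function $W'=\max(W,K\log|z|^2)$ is quasi-psh on $X\times\{|z|<1\}$. The multiplier ideal of $k^2W'$ is $\C^*$-invariant and contains $z^{k^2K}$. Let $\cX$ be an equivariant log resolution of this ideal and of the central fibre, on which the ideal becomes $\cO(-D')$.

Let $h$ be a Green function of $-D'/k^2$. By Demailly's approximation \cite{Dem92} we may add a constant so that $W'\le h$ for $s\ge1$. By definition of the multiplier ideal, $\int_1^\infty e^{-s}\int_Xe^{k^2(h_s-w'_s)}\omega^n\,ds<\infty$. Together with \eqref{eq:a}, this gives a sequence $s\to\infty$ along which
\[
\int_Xe^{k^2(h_s-w'_s)}\omega^n\le e^s,\qquad\int_Xe^{a_s}\omega^n\le e^{s/k}.
\]

Put $g=h+(k-1)a/k^2$ and $v_s=P_\theta(g_s)\ge w_s$. After adding $(K+1)s$, which changes neither $J$ nor $J_\chi$, Proposition \ref{prop:slope} applies to $v_s$. On a fixed small ball of $X$ the functions $g_s$ are uniformly bounded, so $v_s\le\Vt+C'$ with $C'$ independent of $s$. Two applications of \eqref{eq:gibbs} give
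\[
k\int_X(g_s-w'_s)\MA(w_s)\le\Ent(w_s)+2s/k .
\]
The measure $\MA(v_s)$ is carried by $\{v_s=g_s\}$. Using \eqref{eq:concave} and \eqref{eq:deep}, we get
\begin{align*}
\big(1-\tfrac1k\big)\int_Xa_s\MA(v_s)&\le k\int_X(v_s-w_s)\MA(v_s)\le k\,(E(v_s)-E(w_s))\\
&\le k\int_X(v_s-w_s)\MA(w_s)\le\Ent(w_s)+3s/k+kC' .
\end{align*}
So for large $s$ in our sequence, and with $C$ independent of $k$,
\[
\Ent^{\NA}\le\frac{\Ent(w_s)}s+\frac Ck,\qquad0\le\frac{E(v_s)-E(w_s)}s\le\frac Ck .
\]
Apply Lemma \ref{lem:key} to $w_s-C'\le v_s-C'$ with $T=3K_0s$. By \eqref{eq:moment}, this is allowed for large $s$ once $K_0$ exceeds a constant independent of $k$. We obtain
\[
\tfrac1s\big(E_\omega(v_s)-E_\omega(w_s)\big)\le CC_\vep/k+3\vep K_0+2n\,s^{-1}\TT_{2K_0s}(w_s).
\]
Choose first $K_0$, using Lemma \ref{lem:tight}, then $\vep$, then $k$. All the errors become arbitrarily small. By \eqref{eq:chi} and Proposition \ref{prop:slope}, the upper limit in the statement is at least $\cM^{\NA}-\sigma J^{\NA}$, up to these errors.
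\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The analytic inequality implies the algebraic one by Proposition \ref{prop:slope}.

Conversely, suppose that for some $\vep>0$ there are $u_j\in\cH$ with $\sup u_j=0$ and
\[
\cM(u_j)-\sigma J(u_j)\le-\vep T_j-j,\qquad T_j=\osc(u_j-\Vt).
\]
The energy terms are $O(T_j)$, so $T_j\to\infty$. The geodesic $w^j_s$ from $\Vt$ to $u_j$ on $[0,T_j]$ is $1$-Lipschitz. It satisfies $\sup w_s^j=0$, and $J$ is linear along it. By Proposition \ref{prop:convex},
\[
\cM(w^j_s)-\sigma J(w^j_s)\le C-\vep s .
\]
Hence $\Ent(w^j_s)\le C(1+s)$. By compactness and (P5), a subsequence converges in $d_1$ to a geodesic ray satisfying \eqref{eq:ray}. The energies converge by (P2), so the last inequality passes to the limit. By Proposition \ref{prop:ray}, $\cM^{\NA}<\sigma J^{\NA}$ for some test configuration.
\end{proof}

\section{Analytically log terminal classes}

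\begin{remark}\label{rk:klt}
Let $\pi:X\to Y$ be a log resolution of a compact K\"ahler variety with klt singularities, and let $\theta$ be the pull-back of a K\"ahler form. Write $K_X=\pi^*K_Y+\sum a_iE_i$. The class $\pi^*K_Y$ has a representative between $\pm C\theta$, which contributes $O(J)$ to $\cM$. Since $\alpha^{n-1}\cdot E_i=0$, equality holds in Lemma \ref{lem:current}(ii) for $T=[E_i]$. Hence
\[
\cM(u)=\Ent(u)-\int_X\log\prod|s_{E_i}|^{2a_i}\,\MA(u)+O(1+J(u)).
\]
The product lies in $L^p$ for some $p>1$, so \eqref{LT} follows from \eqref{eq:gibbs}.
\end{remark}

For the rest of this section we assume \eqref{LT}. By Lemma \ref{lem:approx} it holds on all of $\Ent(X,\theta)$. The idea of the next proof is that a concentration which lowers $\cM$ at one potential can be grafted onto any other, and then repeated.

\begin{prop}\label{prop:lsc}
Let $u_j\in\Ent(X,\theta)$ converge to $u$ in $d_1$, and suppose that $\cM(u_j)\to\ell<+\infty$. Then $u\in\Ent(X,\theta)$ and $\cM(u)\le\ell$. Consequently $\cM$ is convex along psh geodesics in $\Ent(X,\theta)$.
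\end{prop}

\begin{proof}
Normalize $\sup u_j=0$. By \eqref{LT} the entropies are bounded, so $\ell$ is finite and $u\in\Ent(X,\theta)$. Suppose that $\gamma=\cM(u)-\ell>0$. Let $v\in\cH$ have finite entropy, with $v\le0$. Write $R=\cM-\Ent$.

For fixed $c$, the functions $P_\theta(u_j+c,v)-u_j$ are uniformly bounded. By \eqref{eq:cocycle}, (P2) and (P5),
\[
R(P_\theta(u_j+c,v))-R(u_j)\longrightarrow R(P_\theta(u+c,v))-R(u).
\]
As $c\to\infty$, the right side tends to $R(v)-R(u)$, by (P4) and Lemma \ref{lem:tail}. We can therefore choose $c_j\to\infty$ so that $v_j=P_\theta(u_j+c_j,v)$ satisfies
\begin{equation}\label{eq:graft}
d_1(v_j,v)\to0,\qquad R(v_j)-R(u_j)\to R(v)-R(u).
\end{equation}

Let $f_j,g,h_j$ be the densities of $\MA(u_j),\MA(v),\MA(v_j)$, and let $A_j=\{u_j\le-c_j\}$. The volume of $A_j$ tends to $0$, and so does $\int_{A_j}f_j\,\omega^n$. By (P4), $h_j\le g+\mathbf 1_{A_j}f_j$, so $h_j\to g$ in $L^1$. The function $x\log x-x\log_+x$ is bounded and continuous, and
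\[
(x+y)\log_+(x+y)\le x\log_+x+y\log_+y+(x+y)\log2 .
\]
It follows that $\Ent(v_j)\le\Ent(v)+\int_{A_j}f_j\log f_j\,\omega^n+o(1)$.

The measures $\mathbf 1_{X\setminus A_j}f_j\omega^n$ converge weakly to $\MA(u)$. By lower semicontinuity, the last integral is at most $\Ent(u_j)-\Ent(u)+o(1)$. With \eqref{eq:graft} we get $\limsup\cM(v_j)\le\cM(v)-\gamma$.

By Lemma \ref{lem:approx}, there are thus points $v'\in\cH$ arbitrarily close to $v$ with $\cM(v')\le\cM(v)-\gamma/2$. Iterating, we see that $\cM$ is unbounded below on a $d_1$-ball. This contradicts \eqref{LT}.

Convexity now follows from Proposition \ref{prop:convex}, Lemma \ref{lem:approx} and (P5).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Theorem \ref{thm:C} gives (ii)$\Rightarrow$(i), with the same $\sigma$.

Assume $\cM^{\NA}\ge\sigma J^{\NA}$, and let $\sigma'<\sigma$. Suppose that $\cM(u_j)-\sigma'J(u_j)\to-\infty$ with $u_j\in\cH$ and $\sup u_j=0$. By \eqref{LT}, $T_j=J(u_j)\to\infty$. The geodesic from $\Vt$ to $u_j$ on $[0,T_j]$ has unit $d_1$-speed and satisfies
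\[
J(w_s^j)=s,\qquad\cM(w^j_s)\le\sigma's+C .
\]
By \eqref{LT} its entropy is at most $C(1+s)$. A subsequence converges to a ray satisfying \eqref{eq:ray}. By Proposition \ref{prop:lsc} the two displayed relations hold in the limit, which contradicts Proposition \ref{prop:ray}. This proves (i)$\Rightarrow$(ii) and the statement about $\sigma$.

Together, (ii) and \eqref{LT} give $\cM\ge\delta'\Ent-C$. Then (iii) follows from compactness and Proposition \ref{prop:lsc}.

Assume (iii). We argue as in \cite{DR17}. Normalize potentials by $E=0$, and choose a minimizer $u_*$ and a radius $r$ such that all minimizers lie at distance less than $r$ from $u_*$. On the sphere of radius $r$, the sublevel sets of $\cM$ are compact by \eqref{LT} and Proposition \ref{prop:lsc}. So $\cM\ge\cM(u_*)+c$ there, with $c>0$. Convexity gives $\cM\ge\frac cr\,d_1(u_*,\cdot)-C$, and (ii) follows from (P5).
\end{proof}

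\section{Counterexamples}

\subsection{A family of surfaces}
Fix a smooth plane cubic $\Sigma$ defined over $\Q$, with a rational flex as origin. For $x\in\Sigma^{10}$ with distinct entries, let $S_x$ be the blow-up of $\PP^2$ at $x_1,\dots,x_{10}$. Its Picard group has the usual basis $h,e_1,\dots,e_{10}$, and the strict transform of $\Sigma$ is anticanonical. Let $\Lambda=K^\perp$. A \emph{root} is a class $r\in\Lambda$ with $r^2=-2$. Restriction to $\Sigma$ defines
\[
\beta_x\in\Hom(\Lambda,\Sigma),\qquad\beta_x\big(dh-\textstyle\sum m_ie_i\big)=-\sum m_ix_i ,
\]
and $x\mapsto\beta_x$ is an isogeny. We call $x$ \emph{generic} if it lies on no proper subvariety defined over $\bar\Q$. Then $\beta_x$ is injective.

We recall the Cremona action (see \cite{McM07}). The Weyl group is generated by the reflections in $e_i-e_j$ and $h-e_1-e_2-e_3$. Suppose that $\ker\beta_x$ contains no root, and let $w$ be in the Weyl group. Then there is an isomorphism
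\[
f_x:S_x\to S_{x'}\qquad\text{with }f_x^*=w,\quad\beta_{x'}=\beta_x\circ w,
\]
and it extends holomorphically to nearby parameters. For a generator, $f_x$ is a relabelling, or a quadratic transformation centred at three non-collinear points, followed by a projective identification of the image cubic with $\Sigma$.

Consider the roots
\[
r_1=h-e_1-e_2-e_3,\qquad r_2=5h-e_1-e_2-2(e_4+\dots+e_9)-e_{10}.
\]
Three quadratic transformations and a permutation take $r_2$ to $r_1$, and $r_1\cdot r_2=3$. The lattice $W=\Z r_1\oplus\Z r_2$ is primitive. Put
\[
p_0=r_1+\tfrac{3+\sqrt5}2r_2,\qquad p_0'=r_1+\tfrac{3-\sqrt5}2r_2,\qquad\ell=p_0+p_0'\in W .
\]
The classes $p_0,p_0'$ are isotropic and have positive degree, and
\[
p_0\cdot p_0'=5,\qquad p_0\cdot r_2=-\sqrt5,\qquad p_0'\cdot r_2=\sqrt5 .
\]
Let $w$ be the product of the reflections in $r_1$ and $r_2$, in the order for which $wp_0=\mu p_0$ with $\mu>1$. For every class $y$ we have $\mu^{-j}w^jy\to\frac15(y\cdot p_0')\,p_0$.

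Parts (i) and (ii) of the next lemma are a variant of \cite{Les14}. Part (iii) is the construction of Green currents \cite{Can01}, carried out along a stable manifold in the parameter space.

\begin{lemma}\label{lem:surface}
\begin{itemize}
\item[(i)] For generic $x$, the classes $p_0,p_0'$ are nef on $S_x$. The class $\ell$ is nef for all $x$ in a Zariski open set $\mathcal U\neq\emptyset$.
\item[(ii)] The parameters for which $p_0$ is not nef are dense in the Euclidean topology.
\item[(iii)] There is a generic $x$ with the following property. Given a smooth form $\eta\in p_0$ and a K\"ahler form $\omega_S$ on $S_x$, there are uniformly bounded smooth functions $\phi_\vep$, $\vep>0$, with $\eta+\vep\omega_S+dd^c\phi_\vep>0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The classes $w^{j}h$, $j\in\Z$, are pull-backs of $h$, so they are nef. Hence so are $p_0$ and $p_0'$. On the geometric generic fibre, a multiple of the nef and big class $\ell$ is the sum of an ample class and finitely many irreducible curves. This decomposition spreads out, and nefness need only be tested on those curves.

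(ii) Let $r=w^jr_2$ with $j$ large. Then $r\cdot h>0$ and $r\cdot p_0<0$. Suppose $\beta_x(r)=0$. We have $\chi(r)=0$ and $h^2(r)=h^2(r+K)=0$. The restriction sequence shows that $H^1(r)$ surjects onto $H^1(\Sigma,\cO)$. Therefore $h^0(r)=h^1(r)>0$, and $p_0$ is not nef. As $j\to\infty$ the coefficients of $r$ are unbounded, so the subgroups $\{x:\beta_x(r)=0\}$ become dense.

(iii) Fix an isomorphism $W/2W\simeq\Sigma[2]$, and let $\mathbb T\subset\Hom(\Lambda,\Sigma)$ be the set of its extensions. For $\beta_*\in\mathbb T$ and $z\in\C$, define $\beta(y)=\beta_*(y)+z\,(p_0\cdot y)$, using the uniformization $\C\to\Sigma$.

The ratio $(p_0\cdot r_1)/(p_0\cdot r_2)$ is real and irrational. So the restrictions $\beta|_W$ are Zariski dense in $\Sigma^2$, and the $\beta$ are Zariski dense in $\Hom(\Lambda,\Sigma)$. By Baire's theorem we can fix $\beta_*$ with kernel $2W$ such that $\beta$ is generic for all but countably many $z$. This kernel contains no root.

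Since $(w^j-1)\Lambda\subset W$, the differences $\beta_*\circ w^j-\beta_*$ are $2$-torsion. After replacing $w$ by a power, we may assume $\beta_*\circ w=\beta_*$. Then $\beta\mapsto\beta\circ w$ acts by $z\mapsto z/\mu$.

Use $\beta$ as a local parameter near $\beta_*$. Choose forms $\Theta_\beta(y)\in y$ on $S_\beta$, smooth in $\beta$ and linear in $y$, with $\Theta_\beta(h)\ge0$. On a compact neighbourhood of $\beta_*$,
\[
f_\beta^*\Theta_{\beta\circ w}(y)=\Theta_\beta(wy)+dd^c\phi_{\beta,y},\qquad|\phi_{\beta,y}|\le C|y| .
\]
For small $z$ the forward orbit of $\beta$ stays in this neighbourhood. Pulling back $\Theta_{\beta\circ w^j}(h)$, we find
\[
\Theta_\beta(w^jh)+dd^c\phi_j\ge0,\qquad|\phi_j|\le C\sum_{i<j}|w^ih|\le C'\mu^j .
\]
Since $\mu^{-j}w^jh$ tends to a positive multiple of $p_0$, a fixed multiple of $\mu^{-j}\phi_j$, with $j=j(\vep)$ large, has the required property.
\end{proof}

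\subsection{The manifolds}
Fix
\[
N=200,\qquad\lambda=1000,\qquad m=10^7 .
\]
Let $L$ be a multiple of $11h-\sum e_i$ such that, on every $S=S_x$, $L$ is very ample and $L-K_S$, $L-\ell$ are ample. Let $t_0>0$ be a small rational multiple of $\sqrt5$. We omit pull-backs from the notation. We define a manifold $Y$, a divisor $F$, classes $\zeta,p$ and a number $c$ in two ways.

\smallskip
\textbf{Case I.} $Y=S$, $F=\zeta=0$, $p=2t_0p_0$ and $c=1$.

\smallskip
\textbf{Case II.} Let $A=\Sigma\times\Sigma$. A real symmetric $2\times2$ matrix defines a class on $A$, which is nef (equivalently, pseudoeffective) exactly when the matrix is semipositive. Let
\[
a_0=\begin{pmatrix}1&\sqrt5\\ \sqrt5&5\end{pmatrix},\qquad\ell_A=\begin{pmatrix}2&0\\0&10\end{pmatrix},\qquad\cN=\ell_A+\ell\quad\text{on }A\times S .
\]
Let $Y$ be the projective completion of the line bundle $\cN^{-1}$. Let $F$ be its zero section and $\zeta=F+\cN$ the class of the section at infinity. Put $p=2t_0(a_0+p_0)$ and $c=1-t_0$.

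\smallskip
In both cases let $Z\to Y$ be the projective completion of $(L^{-1})^{\oplus N}$, and $\xi$ the class of its divisor at infinity. Put $d=\dim Y\le5$ and $n=N+d$. On $Z$ define
\[
\alpha=\xi+c\zeta+p,\qquad\gamma=\xi+\zeta,\qquad\kappa=m\gamma+\lambda L .
\]

Suppose that $x$ is generic. Then $\alpha$ and $\gamma$ are nef and big, and $\alpha/c-\gamma$ is nef. The last class tends to $0$ with $t_0$. We fix $t_0$ so small that
\begin{equation}\label{eq:small}
n\,(\alpha/c-\gamma)\cdot\alpha^{n-1}<\tfrac1{2n}\,\alpha^n
\end{equation}
and that $2t_0p_0+L$ is ample on every $S_x$. Since $\zeta|_F=0$ and $a_0^2=0$, we have
\begin{equation}\label{eq:null}
\alpha^{n-1}\cdot F=0 .
\end{equation}

The line bundle
\[
\kappa-K_Z-F=(m+N+1)\xi+(m+1)\zeta+(\lambda-N)L-K_S
\]
is globally generated. Indeed, $\xi$ and $\ell_A$ are. So is $j\ell+(\lambda-N)L-K_S$ for every $j\ge0$, because it is the sum of $K_S+3L$ and a nef class. Choose a smooth divisor $B\in|2(\kappa-K_Z-F)|$ transverse to $F$, and let $\pi:X\to Z$ be the double cover branched along $B$. Then $K_X=\kappa-F$, so that on $X$
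\begin{equation}\label{eq:MX}
\cM=\Ent+J_\kappa-J_F+O(1).
\end{equation}
Here and below, a class used as a subscript stands for a smooth representative. We also note that $\pi^*\omega_Z^n\asymp|s_B|\,\omega_X^n$.

\subsection{Stability}
Let $\omega_Y$ be a K\"ahler form on $Y$. For generic $x$ and $\vep>0$, the class $\alpha_\vep=\alpha+\vep\{\omega_Y\}$ is K\"ahler on $Z$ and on $X$.

\begin{prop}\label{prop:stable}
Let $x$ be generic. For small $\vep>0$, the Mabuchi functional of $(X,\alpha_\vep)$ satisfies $\cM\ge\frac1{8n}J-C_\vep$. The pair $(X,\alpha)$ is uniformly K-stable. In Case I, if $x$ is as in Lemma \ref{lem:surface}(iii), the Mabuchi functional of $(X,\alpha)$ satisfies $\cM\ge\frac12\Ent-C$.
\end{prop}

\begin{proof}
Give $L$ a metric with curvature $\omega_L\ge0$. Let $r$ be the logarithm of the squared norm on $(L^{-1})^{\oplus N}$. Off the zero section, $dd^cr=\omega_L+\omega_{\FS}$, where $\omega_{\FS}$ comes from $\PP^{N-1}$. The form $\omega_\xi=dd^c\log(1+e^r)$ is semipositive and represents $\xi$.

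Choose a K\"ahler form $\vartheta\in c\zeta+p+\vep\{\omega_Y\}$ on $Y$, and use $\theta=\omega_\xi+\vartheta\in\alpha_\vep$ as reference form. Normalize potentials by $\sup u=0$. For $0<b<1$, let $\Ent_b\ge0$ be the entropy relative to the probability measure proportional to $|s_F|^{-2b}\omega^n$. Until Step 5, constants may depend on $\vep$ and $b$.

\smallskip
\textbf{Step 1: on $Z$ and on $X$ we have $J_\gamma\ge\frac1{2n}J-C$.}
The functional $J_\theta(u)=E(u)-\int u\MA(u)$ is Aubin's $I-J$, so
\[
\max\big(0,\tfrac1nJ-C\big)\le J_\theta\le nJ .
\]
The class $\alpha_\vep/c-\gamma$ contains a semipositive form $\chi$, and $J_\chi\le\bar\chi J$. For small $\vep$, \eqref{eq:small} gives $\bar\chi\le\frac1{2n}$. The claim follows.

\smallskip
\textbf{Step 2: for $U(N)$-invariant K\"ahler potentials on $Z$,}
\begin{equation}\label{eq:sobolev}
J_{\omega_L}\ge-\frac6{(N-1)^2}\Ent_b-7J-C .
\end{equation}
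Write $\Phi(y,r)=u+\log(1+e^r)$, with $y\in Y$. The variable $t=\Phi_r$ ranges over $(0,1)$. Put
\[
u_t(y)=\inf_r(\Phi(y,r)-tr)-\inf_r(\log(1+e^r)-tr)\le0,
\]
and let $\vartheta_t=\vartheta+t\omega_L$ and $\omega_t=\vartheta_t+dd^cu_t$, which are forms on $Y$. Completing the square in the $r$-direction gives
\[
\theta_u=\omega_t+t\,\omega_{\FS}+\Phi_{rr}^{-1}\,dt\wedge d^ct .
\]
The variation of $u_t$ equals the variation of $u$ at the corresponding point. Integrating the first variations of the energies from $0$ to $u$, we find, with a common constant $c_1>0$,
\begin{align*}
E_{\omega_L}(u)&=\frac{c_1}d\binom{n-2}{N-1}\int_0^1t^{N-1}\int_Yu_t\sum_{j=0}^{d-1}\omega_t^j\wedge\vartheta_t^{d-1-j}\wedge\omega_L\,dt,\\
E_{\omega_{\FS}}(u)&=\frac{c_1}{d+1}\binom{n-2}{N-2}\int_0^1t^{N-2}\int_Yu_t\sum_{j=0}^{d}\omega_t^j\wedge\vartheta_t^{d-j}\,dt .
\end{align*}
The ratio of the two binomial coefficients is $d/(N-1)$, and $t\omega_L\le\vartheta_t$. Hence
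\[
-E_{\omega_L}(u)\le-\frac{d+1}{N-1}E_{\omega_{\FS}}(u).
\]
The function $\rho=r-\log(1+e^r)\le0$ satisfies $\theta_\rho\ge\omega_{\FS}$, and $e^{-(N-1)\rho}|s_F|^{-2b}$ is integrable. By Lemma \ref{lem:current}(i) and \eqref{eq:gibbs},
\[
-E_{\omega_{\FS}}\le(n+1)J+\tfrac1{N-1}\Ent_b+C .
\]
Since $J_{\omega_L}\ge E_{\omega_L}$ and $6(n+1)\le7(N-1)$, this proves \eqref{eq:sobolev}.

\smallskip
\textbf{Step 3: removing the symmetry.}
Put $\kappa'=2\kappa-\gamma+\frac1{6n^2}\alpha_\vep$, and consider
\[
\mathcal F_X=\Ent_b+J_{\kappa'}\ \text{ on }X,\qquad\mathcal F_Z=\Ent_b+3J_{\kappa'}\ \text{ on }Z .
\]
For $b$ close to $1$, the classes $\kappa'-K_X-bF$ and $3\kappa'-K_Z-bF$ are K\"ahler. Up to bounded terms, each functional is therefore the Mabuchi functional twisted by $b[F]$ plus a K\"ahler form. Such a functional is convex and lower semicontinuous on $\cE^2$ \cite[Theorem 1.2]{BDL17}, which is a complete CAT(0) space \cite{Dar17}.

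We may take all forms invariant, under the covering involution on $X$ and under $U(N)$ on $Z$. The nearest-point projection of an invariant potential onto a nonempty sublevel set is then invariant. So each infimum can be computed on invariant potentials. On $Z$ we may further restrict to smooth K\"ahler ones. This follows from the approximation in entropy of \cite[Section 3]{BDL17}, in which the smooth densities can be averaged over $U(N)$.

On such potentials, Steps 1 and 2 give
\[
\mathcal F_Z\ge\Big(1-\frac{36\lambda}{(N-1)^2}\Big)\Ent_b+\Big(\frac{3(2m-1)}{2n}-42\lambda\Big)J-C\ge-C .
\]
Hence $\mathcal F_Z\ge-C$ on $\cE^2$. An invariant potential on $X$ has the form $\pi^*u$. Since $|s_B|^{-3/2}|s_F|^{-2b}$ is integrable, \eqref{eq:gibbs} gives
\[
\Ent_b(\pi^*u)=\Ent_b(u)+\int_Z\log|s_B|\,\MA(u)+O(1)\ge\tfrac13\Ent_b(u)-C .
\]
So $\mathcal F_X\ge-C$ as well. By Step 1, $\Ent_b+2J_\kappa\ge\frac1{3n}J-C$ on $X$. Equivalently,
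\begin{equation}\label{eq:half}
\Ent_b+J_\kappa\ge\tfrac12\Ent_b+\tfrac1{6n}J-C .
\end{equation}

\smallskip
\textbf{Step 4: K-stability.}
Lemma \ref{lem:current}(ii), applied to $[F]$, gives $\Ent\ge\Ent_b+bE_F-C$. By \eqref{eq:MX} and \eqref{eq:half},
\[
\cM\ge\big(\tfrac1{6n}-\bar F\big)J-(1-b)E_F-C .
\]
By \eqref{eq:null}, $\bar F\to0$ as $\vep\to0$. For fixed $\vep$ we have $|E_F|\le C_\vep(1+J)$, because the class is K\"ahler. Taking $\vep$ small and then $b$ close to $1$, we get $\cM\ge\frac1{8n}J-C_\vep$.

By Proposition \ref{prop:slope}, $\cM^{\NA}\ge\frac1{8n}J^{\NA}$ for $\alpha_\vep$. Fix $(\cX,D)$ and let $\vep\to0$. Positive intersection products are continuous on the big cone \cite{BEGZ10}. The number $\langle\cA\cdot\alpha^n\rangle$ does not decrease when a semipositive form is added to $\alpha$. So the same inequality holds for $\alpha$.

\smallskip
\textbf{Step 5: uniformity in Case I.}
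Let $x$ be as in Lemma \ref{lem:surface}(iii). We can take $\vartheta=\eta+\vep\omega_Y+dd^c\phi_\vep$, with $\eta\in p$ fixed and $\phi_\vep$ uniformly bounded. The constant in Step 1 comes from a lower bound for $\int u\,\theta^n$. This bound is now uniform, by the Chern--Levine--Nirenberg inequality. The twisting forms in Step 3 can be taken to be fixed forms plus a multiple of $\theta$. All other constants in Steps 2 and 3 are independent of $\vep$.

Put $\theta_\vep=\omega_\xi+\eta+\vep\omega_Y$. The functions $V_{\theta_\vep}$ are uniformly bounded and decrease to $V_{\theta_0}$. Moving the base point from $\phi_\vep$ to $V_{\theta_\vep}$ changes $\cM$ by a bounded amount. So \eqref{eq:half} reads $\cM\ge\frac12\Ent-C$ for $\theta_\vep$, with $C$ independent of $\vep$.

Let $u$ be a bounded $\theta_0$-psh function on $X$ of finite entropy. As in \cite{DNL,DTT}, solve
\[
(\theta_\vep+dd^cu_\vep)^n=e^{u_\vep-u}(\theta_0+dd^cu)^n .
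\]
By the comparison principle $u_\vep\searrow u$. The energies converge by Bedford--Taylor theory, and the entropies converge by dominated convergence. This gives the inequality for $u$.
\end{proof}

\subsection{Instability}
The next lemma is a quantitative analogue of the principle that singularities worse than log canonical are destabilizing \cite{Oda13}. The class itself is nef. It only has to look very singular at a sequence of scales.

\begin{lemma}\label{lem:liouville}
Let $\{\theta\}$ be nef and big on a compact K\"ahler manifold $(Z,\omega)$ of dimension $n$, and let $\kappa$ be a smooth closed real $(1,1)$-form. Suppose that for every $k\ge1$ there are $\tau\in(0,1)$, a smooth function $\psi$ and a number $R\ge k\tau^{-n-1}(1+\osc\psi)$ such that
\begin{equation}\label{eq:Lk}\tag{$*_k$}
\theta+\tau(\kappa+\omega/k)+dd^c\psi\ge0,\qquad\int_{\{\Vt<-2\tau R\}}\omega^n>e^{-R}.
\end{equation}
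Then $\Ent+J_\kappa$ is unbounded below on $\cH$.
\end{lemma}

\begin{proof}
Constants in this proof do not depend on $k$. Let $u\in\cH$ have finite entropy and $\sup u=0$. Since the class is nef, equality holds in Lemma \ref{lem:current}(ii) for $T=\theta_{\Vt}$. As $\MA(\Vt)$ is carried by $\{\Vt=0\}$, this gives
\[
-E_\theta(u)\le\int_Z\Vt\MA(u)+(n+1)J(u).
\]
Apply the same lemma to the form in \eqref{eq:Lk}, and bound $E_\omega$ by Lemma \ref{lem:approx}. We obtain
\begin{equation}\label{eq:upper}
\Ent(u)+J_\kappa(u)\le\Big(1+\frac Ck\Big)\Ent(u)+\frac1\tau\int_Z\Vt\MA(u)+\frac C\tau\big(1+\osc\psi+J(u)\big).
\end{equation}

Let $\nu$ be the normalized restriction of $\omega^n$ to $\{\Vt<-2\tau R\}$. Its entropy is at most $R$. For $\vep\in(0,1)$, let $u\in\cH$ solve $\MA(u)=(1-\vep)\omega^n+\vep\nu$ with $\sup u=0$ \cite{BEGZ10}. Then
\[
\Ent(u)\le\vep R,\qquad\int_Z\Vt\MA(u)\le-2\tau\vep R .
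\]
By \eqref{eq:gibbs} and \eqref{eq:MT}, $\int(\Vt-u)^q\,d\nu\le CR\,(1+J(u))^{1/n}$. By \eqref{eq:concave} and H\"older's inequality,
\[
J(u)\le\int_Z(\Vt-u)\MA(u)\le C+C\vep R^{\frac n{n+1}}(1+J(u))^{\frac1{n+1}} .
\]
Hence $J(u)\le C+C\vep^qR$. Take $\vep=c_2\tau^n$ with $c_2>0$ small and fixed. For large $k$, \eqref{eq:upper} gives
\[
\Ent(u)+J_\kappa(u)\le-\frac{\vep R}2+\frac C\tau(1+\osc\psi)\le\Big(C-\frac{c_2k}2\Big)\frac{1+\osc\psi}\tau\longrightarrow-\infty .\qedhere
\]
\end{proof}

\begin{prop}\label{prop:unstable}
In both cases there is a generic $x$ such that, for every choice of $B$, the Mabuchi functional of $(X,\alpha)$ is unbounded below.
\end{prop}

\begin{proof}
The manifolds $Z_x$ form a smooth projective family over $\mathcal U$. Choose forms $\theta\in\alpha$, $\kappa$ and $\omega$ depending smoothly on $x$. Let $x_0\in\mathcal U$ be a parameter at which $p_0$ is not nef. We claim that, for each $k$, the conditions of Lemma \ref{lem:liouville} at level $k$ hold on a neighbourhood of $x_0$.

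\smallskip
\textbf{Step 1: a negative curve.}
We work over $x_0$, and put $p_S=2t_0p_0$. Let $t\in(0,1)$ be the least number for which $p_S+tL$ is nef, and put $\tau=t/\lambda$. Then $\alpha+\tau\kappa$ is nef. So there is a smooth $\psi$ making the form in \eqref{eq:Lk} strictly positive. This persists for nearby $x$, with $\osc\psi$ bounded.

There is an irreducible curve $\Gamma$ with $(p_S+\frac34tL)\cdot\Gamma<0$. Since $p_S$ is pseudoeffective, $\Gamma^2<0$. Since $p_S\cdot\Sigma=0$, we have $\Gamma\ne\Sigma$. Hence $K_S\cdot\Gamma\le0$ and $\Gamma^2\ge-2$.

Fix a smooth form $\eta\in p_S$ and put $V=V_{\eta+t\omega_L/2}$. Its generic Lelong number $\nu$ along $\Gamma$ satisfies $(p_S+\frac t2L-\nu\Gamma)\cdot\Gamma\ge0$. Thus $\nu\ge t/8$, and
\begin{equation}\label{eq:lelong}
V\le\tfrac t8\log|s_\Gamma|^2+C .
\end{equation}

\smallskip
\textbf{Step 2: the sublevel sets of $\Vt$ over $x_0$.}
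We treat Case II; in Case I omit the second variable. Give $\cN$ a product metric whose curvature along $S$ is at most $\omega_L$. Let $r'$ be the logarithm of the squared norm on $\cN^{-1}$. Changing $\theta$ in its class changes $\Vt$ by a bounded function. So we may assume that
\[
\Phi=\Vt+\log(1+e^r)+c\log(1+e^{r'})
\]
depends only on $(r,r')$ and on the point of $A\times S$, and that it is psh with respect to a form in $p$ which restricts to $\eta$ on each copy of $S$.

The function $\Phi$ is convex in $(r,r')$, with slopes $(y,y')\in[0,1]\times[0,c]$. Put $\Phi_{y,y'}=\inf_{r,r'}(\Phi-yr-y'r')\le2\log2$. By Kiselman's principle, its restriction to each copy of $S$ is $(\eta+(y+y')\omega_L)$-psh or identically $-\infty$. Hence $\Phi_{y,y'}\le V+2\log2$ whenever $y+y'\le t/2$. Inverting the Legendre transform gives, for $R'>0$,
\[
\Vt\le\max(V,-tR'/2)+C\qquad\text{on }\{r\le-R',\ r'\le-R'\}.
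\]
Impose also $\log|s_\Gamma|^2\le-4R'$. By \eqref{eq:lelong}, $\Vt\le-tR'/2+C$ on a set of volume at least $C^{-1}e^{-(N+5)R'}$. Put $R=240R'$, so that $2\tau R=0.48\,tR'$. Since $N+5<240$, the second condition in \eqref{eq:Lk} holds at $x_0$ for all large $R$.

\smallskip
\textbf{Step 3: conclusion.}
The function $\Vt$ is upper semicontinuous on the total space of the family. Indeed, in local holomorphic trivializations, any $L^1$ limit of the functions $V_{\theta_x}$ as $x\to x_0$ is $\theta_{x_0}$-psh and nonpositive, and Hartogs' lemma applies. So, for a fixed large $R$, the volume condition persists near $x_0$. This proves the claim.

By Lemma \ref{lem:surface}(ii), for each $k$ the conditions hold on a dense open subset of $\mathcal U$. Generic parameters form a residual set. By Baire's theorem, some generic $x$ satisfies the conditions for all $k$. For this $x$ the class $\alpha$ is nef, so $\Ent+J_\kappa$ is unbounded below on $Z$.

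By \eqref{eq:null}, equality holds in Lemma \ref{lem:current}(ii) for $[F]$, and therefore $J_F\ge-C$. Also $\Ent(\pi^*u)\le\Ent(u)+C$, and $V_{\pi^*\theta}=\pi^*\Vt$. We conclude by \eqref{eq:MX}.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Take Case II, with $x$ as in Proposition \ref{prop:unstable}. The class
\[
\mathcal L=\alpha+t_0F=\xi+\zeta+t_0\big(2(a_0+p_0)-\cN\big)
\]
is big. It is rational, because $2(a_0+p_0)-\cN$ is $\sqrt5$ times an integral class.

Let $\nu$ be the generic Lelong number along $F$ of a positive current in $\mathcal L$ on $Z$. Then $(\mathcal L-\nu F)|_F$ is pseudoeffective \cite{Bou04}. So is its restriction to a general copy of $A$, which is $2t_0a_0+(\nu-t_0)\ell_A$. As $a_0$ has rank one, $\nu\ge t_0$. The same bound holds on $X$, since potentials with minimal singularities pull back to such potentials.

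Thus $u\mapsto u+t_0\log|s_F|^2$ is a bijection between the potentials of $\alpha$ and those of $\mathcal L$. It preserves non-pluripolar products. It changes $\cM$, $J$ and $\osc(u-\Vt)$ by bounded amounts. By Proposition \ref{prop:stable} and Theorem \ref{thm:C}, $(X,\mathcal L)$ is uniformly K-stable. By Proposition \ref{prop:unstable}, its Mabuchi functional is unbounded below. Both properties are invariant under scaling, so we may replace $\mathcal L$ by an integral multiple.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Take Case I, where $K_X=\pi^*\kappa$ is ample. Construct $(X',\alpha')$ from a parameter $x'$ as in Lemma \ref{lem:surface}(iii). By Proposition \ref{prop:stable} it is uniformly K-stable and satisfies \eqref{LT}. Theorem \ref{thm:D} gives (ii).

Let $x$ be as in Proposition \ref{prop:unstable}. Both $x$ and $x'$ lie over the generic point of the $\Q$-variety $\Sigma^{10}$. So some automorphism of $\C$ takes $x'$ to $x$. It takes $Z_{x'}$ to $Z_x$, preserves the classes $\xi,h,e_i$, and takes the branch divisor to a smooth divisor in the corresponding linear system. The conjugate pair $(X,\alpha)$ is therefore one of those attached to $x$. It is uniformly K-stable by Proposition \ref{prop:stable}, and it satisfies (iii) by Proposition \ref{prop:unstable}.
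\end{proof}

\begin{remark}
The class $\alpha'$ is not the pull-back of a K\"ahler class under a morphism. Indeed, its restriction to the zero section $S\subset Z$ is a nonzero isotropic class which is not proportional to a rational one. Such a class cannot become the pull-back of a class on a curve after a finite cover.
\end{remark}

\end{document}
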